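\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Hurwitz covers and the string exponent]{Hurwitz covers of higher genus and the string exponent to first order in the central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq2$, the mean of $\log(\det\Delta/\mathrm{Area})$ over random simple branched covers of the round sphere of genus $g$ and degree $d$ is shown to be $\kappa d+\frac35(g-1)\log d+O(\sqrt{\log d})$. The coefficient of $\log d$ is the one predicted, to first order in the central charge, by Knizhnik--Polyakov--Zamolodchikov, David and Distler--Kawai.
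\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the spectral geometry of the covers counted by simple Hurwitz numbers. Fix $g\geq2$, put $N=2d+2g-2$, and build a random surface as follows:
\begin{itemize}
\item sample $N$ independent points $b_1,\dots,b_N$ of the unit sphere from a law $\nu$ with bounded logarithmic potential, for instance the uniform law;
\item pick uniformly one of the $H_{g,d}$ connected covers $f\colon C\to\mathbb P^1$ of degree $d$ that are simply branched over these points and unbranched elsewhere;
\item pull the round metric back to $C$.
\end{itemize}
The surface has genus $g$ and area $4\pi d$. Let $\det\Delta_f$ be the zeta-regularized product of the non-zero eigenvalues of its Friedrichs Laplacian, and put $\cD(f)=\log(\det\Delta_f/4\pi d)$.

The enumeration of such covers is well understood. It is governed by the ELSV formula \cite{ELSV} and by topological recursion \cite{EO,BM,EMS}. Borot, Kramer, Lewanski, Popolitov and Shadrin \cite{BKLPS} used the cut-and-join equation to obtain the corresponding statements for completed $3$-cycles, and for all completed cycles in genus zero. The general case was settled in \cite{DKPS}. These theorems count covers, and say little about their shape.

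The shape matters because Zvonkine \cite{Zv} proposed these covers as a model of two-dimensional gravity. His evidence includes the asymptotics
\begin{equation}\label{eq:H}
H_{g,d}/N!\sim C_g\,e^d\,d^{\frac52(g-1)-1},\qquad C_g>0,
\end{equation}
whose exponent is that of Polyakov's theory without matter. Matter of central charge $\mathbf c$ is added by weighting each surface with $e^{-\mathbf c\cD/2}$. For this model the prediction of \cite{KPZ,Da,DK} reads as follows.

\begin{conjecture}[KPZ--DDK formula]\label{conj}
For $\mathbf c<1$ and $d\to\infty$,
\[
\frac{H_{g,d}}{N!}\,\E\,e^{-\mathbf c\cD/2}\asymp\mu(\mathbf c)^d\,d^{(1-g)(\gamma_{\rm str}-2)-1},\qquad
\gamma_{\rm str}=\frac{\mathbf c-1-\sqrt{(1-\mathbf c)(25-\mathbf c)}}{12}.
\]
\end{conjecture}

The exponent is known in the continuum, where Liouville theory has been constructed in every genus \cite{GRV}. It is also known for solvable lattice models at special values of $\mathbf c$, see e.g.\ \cite{BK}. Weighting by a regularized determinant is studied in \cite{APPS}, and the leading order of $\log\det\Delta$ on random hyperbolic surfaces is found in \cite{Na}. For our surfaces, Kalvin and Kokotov \cite{KK} expressed $\det\Delta_f$ through the Bergman tau function, up to a constant on each Hurwitz space.

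Since $\gamma_{\rm str}=-\frac12+\frac3{10}\mathbf c+O(\mathbf c^2)$, formal differentiation of Conjecture~\ref{conj} at $\mathbf c=0$ predicts a term $\frac35(g-1)\log d$ in $\E\,\cD$. We prove this prediction.

\begin{theorem}\label{thm:main}
There is a constant $\kappa_\nu$ such that for every $g\geq2$, as $d\to\infty$,
\[
\E\,\cD(f)=\kappa_\nu d+\tfrac35(g-1)\log d+O\big(\sqrt{\log d}\,\big).
\]
\end{theorem}

Conjecture~\ref{conj} itself remains open for $\mathbf c\neq0$. We know of no earlier determination of this coefficient for a discrete model of genus $g\geq2$. The proof makes no use of Liouville theory.

The argument has three steps. First, Deligne's isometry and the integrality of Mumford's isomorphism split $\E\,\cD$ into a sum over the vertices of a random monodromy graph and the mean of $\log\det Y$, where $Y$ is the imaginary part of a period matrix. The vertex weight is Mandelstam's three-string vertex \cite{Ma}; see \cite{IM} for the corresponding factorization in the physics literature.

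Second, we evaluate the vertex sum. It is an expectation at an intermediate time of the cut-and-join evolution. We show that such expectations obey topological recursion on a family of spectral curves, by running the argument of \cite{BKLPS} backwards, from loop equations to the cut-and-join equation. We then estimate them uniformly near a cusp of the family. The logarithm comes from cycles of length about $d^{3/4}$.

Third, we bound the period matrix term. The Hodge bundle has curvature, so this term is not given by a sum over vertices. The curvature swept out by one branch point turns out to be $O(d^{-3/2})$ per cover, and we show that this is just small enough.

\subsection{Organization of the paper}
Section~\ref{sec:det} reduces $\E\,\cD$ to monodromy graphs and period matrices. Section~\ref{sec:cor} sets up the correlators and their topological recursion, and Section~\ref{sec:crit} estimates them near the critical point. Section~\ref{sec:means} computes the logarithmic term. Section~\ref{sec:period} treats the period matrix and completes the proof of Theorem~\ref{thm:main}.

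Throughout, $C$ and $c$ denote large and small positive constants. These, and the constants implied by $O$, $\lesssim$ and $\asymp$, depend only on $g$, $\nu$ and fixed auxiliary choices. The sign $\oint$ includes the factor $1/2\pi i$.

\section{Determinants and monodromy graphs}\label{sec:det}

\subsection{Plumbing}
Let $d\geq3$, so that the covers have no automorphisms, and suppose that $0<|b_1|<\dots<|b_N|<\infty$. Collapsing the components of the level sets of $|f|$ turns $C$ into its \emph{monodromy graph} $\Gamma$, cf.\ \cite{CJM}. This graph has first Betti number $g$, trivalent vertices $1,\dots,N$, and $2d$ legs. An edge $e$ has a weight $k_e$, the degree of $f$ on the corresponding annulus, and legs have weight $1$. \emph{Level} $j$ consists of the edges and legs over $|b_j|<|f|<|b_{j+1}|$. The law of $\Gamma$ does not depend on $b$.

At a vertex we count descending weights positively and ascending weights negatively, so that $k_1+k_2+k_3=0$. Put
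\[
S=\sum_ik_i\log|k_i|,\qquad V=\frac12\log|k_1k_2k_3|+S\sum_i\frac1{k_i},\qquad
\ell_{12}=-S\Big(\frac1{k_1}+\frac1{k_2}\Big)=\frac{Sk_3}{k_1k_2}.
\]
As $S$ and $k_1k_2k_3$ have the same sign, $\ell_{12}>0$.

\begin{definition}
A half-edge at a vertex is \emph{essential} unless it is a leg or a bridge leading to a tree. Let $V(\Gamma)$ be the sum of $V$ over all vertices. Let $L(\Gamma)$ be the sum of $\ell$ over all unordered pairs of essential half-edges at a common vertex.
\end{definition}

Attach to the vertex $j$ a sphere with the function $f_j=\mathrm{const}\cdot z^{k_1}(1-z)^{k_2}$, scaled to equal $1$ at its critical point $z_*=-k_1/k_3$. The coordinates $t_i=f_j^{1/k_i}$ identify disjoint neighbourhoods of $0,1,\infty$ with the unit disc. In terms of $(z_1,z_2,z_3)=(z,1-z,1/z)$ we have
\begin{equation}\label{eq:dt}
|dt_i/dz_i|=e^{-S/k_i}\quad\text{at }z_i=0.
\end{equation}
Gluing along each edge by $tt'=q_e$ gives a family of nodal curves over the polydisc $\{|q_e|<1\}$. If $q_e^{k_e}=b_i/b_j$ for each edge $e$ joining $i<j$, the functions $b_jf_j$ glue to a cover with graph $\Gamma$. Every such cover is obtained equally often.

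Hence, if the $b_j$ are independent and uniform on their circles, then conditionally on $\Gamma$ the pair $(b,q)$ is Haar distributed on a coset of a compact group. This group contains the flow $b_j\mapsto e^{ij\theta}b_j$, which rotates all the $q_e$ in the same direction. Therefore
\begin{equation}\label{eq:mean}
\E[h(q)\mid\Gamma]=h(0)\qquad\text{for $h$ pluriharmonic on the polydisc}.
\end{equation}

For $\chi\in H_1(\Gamma,\mathbb R)$ let $\omega_\chi$ be the holomorphic form with period $\chi_e$ around the neck $e$. Put $Y(\chi,\chi')=\frac i2\int\omega_\chi\wedge\overline{\omega}_{\chi'}$. This is the imaginary part of a period matrix, and $\det Y$ is taken in an integral basis. By \cite[Chapter III]{Fay},
\begin{equation}\label{eq:Y}
Y(\chi,\chi')+\frac1{2\pi}\sum_e\chi_e\chi'_e\log|q_e|
\end{equation}
is pluriharmonic on the whole polydisc. If $\chi=\chi'$ is a simple cycle, \eqref{eq:dt} shows that its value at $q=0$ is $\frac1{2\pi}\sum\ell$, summed over the pairs of half-edges through which $\chi$ passes. Integrating over the necks alone gives
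\begin{equation}\label{eq:neck}
Y(\chi,\chi)\geq\frac1{2\pi}\sum_e\chi_e^2\,\big|\log|q_e|\big|.
\end{equation}

\subsection{The determinant}

\begin{proposition}\label{prop:det}
There is an invertible holomorphic function $u_\Gamma$ on the polydisc, with $\log|u_\Gamma(0)|=V(\Gamma)$, such that
\begin{equation}\label{eq:det}
\cD(f)=\log\det Y+\frac16\log|u_\Gamma(q)|
-\sum_{j=1}^N\bigg(\frac14\log\big(|b_j|+|b_j|^{-1}\big)+\frac{\log|b_j|}6\sum_{i}\frac1{k_i(j)}\bigg)+\kappa_0d+C'_g .
\end{equation}
Here $\kappa_0$ is absolute and $C'_g$ depends only on $g$. Moreover, near any configuration of distinct finite branch points, and for any homology marking, $\cD-\log\det Y+\frac14\sum_j\log(1+|b_j|^2)$ is pluriharmonic in $b$.
\end{proposition}

The last assertion is due to \cite{KK}. What we add is the value $|u_\Gamma(0)|$.

\begin{proof}
Let $K$ be the relative dualizing sheaf. The forms $df_j/f_j$ glue to a section $\omega$ of $K$ over the polydisc. It has simple zeros at the $N$ critical points $x_j$ and simple poles at the $2d$ points $p$ corresponding to the legs. It identifies the Deligne pairing $\av{K,K}$ with $\bigotimes K_{x_j}\otimes\bigotimes K_p^{-1}$. With $t_{*j}^2=f_j-1$ we obtain a frame $\sigma=\bigotimes dt_{*j}\otimes\bigotimes dt_p^{-1}$ of $\av{K,K}$.

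Let $\Lambda$ be the wedge product of the forms $2\pi i\,\omega_\chi$ over an integral basis. Under Mumford's isomorphism $(\det H^0(K))^{12}\cong\av{K,K}\otimes\mathcal O(\text{boundary})$ we can write $\sigma/\prod_eq_e=u(q)\Lambda^{12}$ with $u$ invertible.

\emph{The metric part.} Let $m_0$ be a smooth conformal metric on $C$. Deligne's theorem \cite{De} says that Mumford's isomorphism is an isometry for the Quillen metric, up to a factor depending on $g$. That is,
\[
\cD(m_0)+\tfrac16\log\|\sigma\|_{m_0}=\log\det Y+\tfrac16\log|u(q)|+\tfrac16\sum_e\log|q_e|+\mathrm{const}_g .
\]
Write the pulled back metric as $m_f=e^{2\varphi}m_0$. Near $x_j$, in the coordinate $t=t_{*j}$, write $m_f=|t|^2e^{2\varphi_j}|dt|^2$ and $m_0=e^{2\psi_j}|dt|^2$. Let $\mathsf c_f$ and $\mathsf c_0$ be $-1/2\pi$ times the Gaussian curvature forms of the two metrics, without point masses. Kalvin's comparison formula \cite[Theorem 1.1]{Ka} reads
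\[
\cD(f)-\cD(m_0)=\tfrac16\int\varphi\,(\mathsf c_f+\mathsf c_0)+\tfrac16\sum_j\big(\tfrac12\varphi_j(0)-\psi_j(0)\big)+\mathrm{const}\cdot N .
\]
Put $h=\log\|\omega\|_{m_f}=\log\frac12(|f|+|f|^{-1})$. By the definition of the metric on $\av{K,K}$,
\[
\log\|\sigma\|_{m_0}=\int(h+\varphi)\,\mathsf c_0-\sum_j\psi_j(0)-\sum_p\log\|dt_p\|_{m_0}.
\]
We have $\frac1{2\pi}\Delta h=-\sum\delta_p-\mathsf c_f$ and $\frac1{2\pi}\Delta\varphi=\sum\delta_{x_j}+\mathsf c_f-\mathsf c_0$. Green's identity $\int\varphi\,\Delta h=\int h\,\Delta\varphi$ therefore gives
\[
\cD(f)-\cD(m_0)-\tfrac16\log\|\sigma\|_{m_0}
=-\tfrac16\Big(\int h\,\mathsf c_f+\sum_j\big(h(x_j)-\tfrac12\varphi_j(0)\big)-\sum_p\log\|dt_p\|_{m_f}\Big)+\mathrm{const}\cdot N .
\]
The integral is a constant times $d$. Also $e^{\varphi_j(0)}=4/(|b_j|+|b_j|^{-1})$, and $\|dt_p\|_{m_f}=\frac12|b_j|^{\mp1}$ for a leg of signed weight $\pm1$ at the vertex $j$. This proves \eqref{eq:det} with $u$ in place of $u_\Gamma$. The same computation with a local frame proves the last assertion when all $b_j\neq0$. The case $b_j=0$ follows by rotating the sphere.

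\emph{The value at $q=0$.} The central fibre is glued from copies of $(\mathbb P^1_{\mathbb Z};0,1,\infty)$, so it is a $\mathbb Z$-point of $\overline{\mathcal M}_{g,2d}$. Mumford's isomorphism is defined over $\mathbb Z$, uniquely up to sign \cite[Section 3]{Fr}. Norm each line at this point so that its integral generator has norm $1$. Then $|\Lambda|=1$, the frame $1/q_e$ corresponds to $(dt\otimes dt')^{-1}$, and $\av{K,K}$ is a tensor product over the vertices.

Consider one vertex and let $n=\gcd(k_1,k_2)$. If the vertex has no legs, then $K$ has degree one there and $\omega/n$ is a primitive section. So the corresponding factor of $\sigma$ has norm $n|dt_*|$. At $z_*$ we have $|dz/z|=|k_2|/n$ and $|(\log f_j)''|=|k_3^3/k_1k_2|$. Hence
\[
n|dt_*|=n\,\Big|\frac{k_3^3}{2k_1k_2}\Big|^{1/2}\Big|\frac{k_1}{k_3}\Big|\frac{|k_2|}n=\big|\tfrac12k_1k_2k_3\big|^{1/2}.
\]
If there are legs, then $n=1$ and the section $z_*$ does not meet them over $\mathbb Z$, so the same value results. Finally each half-edge, whether a leg or part of an edge, contributes $|dt_i|^{-1}=e^{S/k_i}$. Thus $\log|u(0)|=V(\Gamma)-\frac N2\log2$, and we put $u_\Gamma=2^{N/2}u$.
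\end{proof}

\subsection{Moving the branch points}
Let $P_3$ and $P_0$ be the probabilities that the product of the first two transpositions of a cover is a $3$-cycle and the identity, respectively. Put
\[
\mathsf e=\tfrac1{18}P_3+\tfrac12P_0,\qquad m=(N-1)\,\mathsf e-\tfrac12 .
\]
Let $[b,b']$ be the chordal distance. Let $U(b)$ be the mean of $\cD$ over the covers with branch points $b$, minus $\mathsf e\sum_{i<j}\log[b_i,b_j]$.

For a bilinear form $A$ put $\|A\|_Y^2=\operatorname{tr}(Y^{-1}AY^{-1}\bar A)$. If $Y$ is harmonic in a complex variable $w$, then $\Delta_w\log\det Y=-4\|\partial_wY\|_Y^2$. The next lemma is a case of the formula for the Hodge class in \cite{KKZ}.

\begin{lemma}\label{lem:mass}
Fix all branch points but one, denoted by $b$, at pairwise different mutual distances and with no two antipodal. The mean over all covers of $\frac2\pi\|\partial_bY\|_Y^2\,d^2b$ is a measure $\mu$ of mass $m$, and $U=\mathrm{const}-\int\log[b,z]\,d\mu(z)$.
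\end{lemma}

\begin{proof}
Away from the fixed points, Proposition~\ref{prop:det} gives $\frac1{2\pi}\Delta U=-\mu+m\,dA/4\pi$, where $dA$ is the round area form. It suffices to show that $U=o(\log[b,b_i])$ near each fixed point $b_i$, since then this equation holds on the whole sphere.

Rotate the sphere and relabel so that the fixed point is $b_1=0$ and $b=b_2$. For small $|b_j|$, the coefficient of $\log|b_j|$ in \eqref{eq:det} is $\frac14-\frac16\sum1/k_i$. It vanishes for $j=1$, so \eqref{eq:det} extends to $b_1=0$. For $j=2$ it equals $0$, $\frac1{18}$ and $\frac12$ for the weights $(1,1,-2)$, $(1,2,-3)$ and $(2,-1,-1)$. Its mean is therefore $\mathsf e$. By \eqref{eq:Y} and \eqref{eq:neck}, $\log\det Y=O(\log\log|b_2|^{-1})$.
\end{proof}

Put $\delta=N^{-3}$. Let $\E_0$ denote the expectation when the $b_j$ are independent and uniform on the circles $|b_j|=e^{j\delta}$.

\begin{proposition}\label{prop:red}
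There is a constant $\kappa'_\nu$ such that
\[
\E\,\cD=\tfrac16\,\E V(\Gamma)+\E_0\log\det Y+\kappa'_\nu d+O(1+Nm).
\]
\end{proposition}

\begin{proof}
Replace the laws of the $b_j$ one at a time. The hypothesis of Lemma~\ref{lem:mass} holds almost surely, and all the laws have bounded potentials. So each step changes the mean of $U$ by $O(m)$. Since $\mathsf e\binom N2=\frac N4+\frac12Nm$, the means of the subtracted sum differ by a constant times $d$, plus $O(1+Nm)$. Finally, $\E_0\cD$ is given by \eqref{eq:det} and \eqref{eq:mean}.
\end{proof}

\section{Correlators and the cut-and-join equation}\label{sec:cor}

\subsection{Correlators}
For a statistic $G$ of the graph put $[G]=\sum_d\E G\cdot H_{g,d}\,t^d/N!$, with the usual automorphism weight for $d=2$. Let
\[
F=[1],\qquad D=t\partial_t,\qquad t=\tau^2,\qquad\tau=\gamma e^{-\gamma^2/2},\qquad\ep=1-\gamma .
\]
By \cite{GJV,Zv}, $F$ is a polynomial in $(1-\gamma^2)^{-1}$ of degree $5g-5$ with positive leading coefficient. This is the source of \eqref{eq:H}.

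Let $\mathcal G$ be the set of values of $\gamma$ with $\re\gamma\geq0$ that correspond to $|t|\leq1/e$, $t\neq1/e$. On $\mathcal G$ we have $|\gamma|<1$. Near $\gamma=1$ we have $1-et=2\ep^2(1+O(\ep))$, and hence $|\arg\ep|\leq\pi/4+o(1)$.

Let $a_k=\hbar k\,\partial/\partial p_k$ and $a_{-k}=\hbar p_k$ for $k>0$, and $a_0=0$. The cut-and-join operator is $Q=\frac1{6\hbar^2}\sum_{k_1+k_2+k_3=0}{:}a_{k_1}a_{k_2}a_{k_3}{:}$. For $0\leq s\leq1$ define
\[
\av{\mathcal O}=\sum_h\hbar^{2h}\av{\mathcal O}_h
=Z^{-1}\langle0|e^{\tau a_1/\hbar^2}e^{(1-s)Q}\,\mathcal O\,e^{sQ}e^{\tau a_{-1}/\hbar^2}|0\rangle,
\]
where $Z$ is such that $\av1=1$. Expanding the exponentials gives monodromy graphs whose vertices occur at increasing times in $[0,1]$, with $\mathcal O$ inserted at time $s$. In particular, if $G$ is the sum over the vertices of a symmetric function $G(k_1,k_2,k_3)$, then
\[
[G]=\frac16\int_0^1\sum G(k_1,k_2,k_3)\,\av{{:}a_{k_1}a_{k_2}a_{k_3}{:}}_g\,ds .
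\]
Requiring a half-edge to be essential replaces $a_k$ by $a_k^\circ=a_k-\av{a_k}_0$.

Let $X=e^x$, $y=\sum a_kX^{-k}$ and $\phi=-\sum a_kX^{-k}/k$, so that $d\phi=y\,dx$. Define $y^\circ$ and $\phi^\circ$ in the same way from $a_k^\circ$. Primes refer to a second variable $X'$. For $k\geq1$ define the normally ordered operators
\begin{align*}
n_k&=a_ka_{-k}=-\frac1{k^2}\oint\!\!\oint(X/X')^k\,dy\,dy',\\
W_k&=-\frac1{k^2}\oint\!\!\oint(X/X')^k\Big(k(\phi-\phi')-\frac{y+y'}2\Big)dy\,dy',\\
L_k&=-k\,a_{-k}\oint X^k\phi^\circ d\phi^\circ+a^\circ_{-k}\oint X^k\phi^\circ dy+(k\to-k).
\end{align*}
In modes, $W_k=a_{-k}\sum_{i+j=k}(\frac34-\frac ki)a_ia_j+(k\to-k)$. Collecting the coefficient of each $\log k$ in $V$ and in $\ell$ gives
\begin{equation}\label{eq:VL}
[V]=\sum_k\log k\int_0^1\av{W_k}_g\,ds,\qquad[L]=\sum_k\log k\int_0^1\av{L_k}_g\,ds .
\end{equation}
If every $\log|k_i|$ is replaced by $1$, then $V$ becomes $\frac32$. Also, the weights on each level add up to $d$. This gives the sum rules
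\begin{equation}\label{eq:sum}
\sum_k\int_0^1\av{W_k}_g\,ds=\tfrac32[N]=3(D+g-1)F,\qquad\sum_k\av{n_k}_g=DF .
\end{equation}

\begin{definition}
The \emph{correlator} $\omega_{h,n}$ is the coefficient of $\hbar^{2h-2+2n}$ in the connected part of $\av{y(X_1)\cdots y(X_n)}\,dx_1\cdots dx_n$, where $|X_1|>\dots>|X_n|$.
\end{definition}

Normal ordering affects only $\omega_{0,2}$, from which it removes $dX_1dX_2/(X_1-X_2)^2$. On the diagonal, $\omega_{0,2}$ always denotes this regularized value. Let $E_{h,n}$ and $G_{h,n}$ be the connected genus $h$ correlators of ${:}y^2{:}\,dx^2$ and ${:}y^3{:}\,dx^3$ with $n$ further points. Thus
\[
E_{h,n}(X;X_I)=\omega_{h-1,n+2}(X,X,X_I)+\sum_{\substack{h_1+h_2=h\\ I_1\sqcup I_2=I}}\omega_{h_1,|I_1|+1}(X,X_{I_1})\,\omega_{h_2,|I_2|+1}(X,X_{I_2}).
\]
The commutator $[y,Q]=-\frac12\partial_x{:}y^2{:}$ gives the cut-and-join equation
\begin{equation}\label{eq:cj}
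\partial_s\omega_{h,n}\big|_x=-\frac12\sum_{i=1}^nd_i\frac{E_{h,n-1}(X_i;X_{[n]\setminus i})}{dx_i^2}.
\end{equation}

\subsection{The spectral curve}
For $0<s<1$ consider the curve with coordinate $\zeta=e^v$ given by
\begin{equation}\label{eq:curve}
x=v+\gamma\big(s\zeta^{-1}-(1-s)\zeta\big)+\gamma^2\big(s-\tfrac12\big),\qquad y=\gamma^2+\gamma(\zeta+\zeta^{-1}).
\end{equation}
Note that $\partial_sx=y$. Put
\[
v_0=\tfrac12\log\tfrac s{1-s},\qquad u=v-v_0,\qquad\lambda=2\gamma\sqrt{s(1-s)},\qquad\eta=|1-\lambda|^{1/2}\asymp|\ep|^{1/2}+|s-\tfrac12| .
\]
Then $x=u-\lambda\sinh u+\mathrm{const}$. The critical points of $x$ are $v=\mathsf a_\pm=v_0\pm u_*$, where $\cosh u_*=1/\lambda$ and $\re\mathsf a_-<0<\re\mathsf a_+$. The symmetry $(s,\zeta,x)\mapsto(1-s,1/\zeta,-x)$ allows us to assume $s\leq\frac12$ in all estimates, and we do so.

Topological recursion \cite{EO} starts from $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=d\zeta_1d\zeta_2/(\zeta_1-\zeta_2)^2$. With $\sigma$ the local deck transformation, it sets
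\begin{equation}\label{eq:TR}
\omega_{h,n+1}(\zeta_0,\zeta_I)=\sum_{\mathsf a}\Res_{\mathsf a}
\frac{\int_{\sigma\zeta}^\zeta\omega_{0,2}(\zeta_0,\cdot)}{2(y(\zeta)-y(\sigma\zeta))\,dx}
\Big(\omega_{h-1,n+2}(\zeta,\sigma\zeta,\zeta_I)+{\sum}'\omega(\zeta,\zeta_{I_1})\,\omega(\sigma\zeta,\zeta_{I_2})\Big).
\end{equation}
The last sum runs over the splittings of $h$ and $I$ that do not involve $\omega_{0,1}$. For every function $P(x)$ holomorphic near $x(\mathsf a)$, these differentials satisfy
\begin{equation}\label{eq:loop}
\Res_{\mathsf a}P\,\omega_{h,n+1}=\Res_{\mathsf a}P\,\frac{E_{h,n}}{dx}=\Res_{\mathsf a}P\,\frac{G_{h,n}}{dx^2}=0 .
\end{equation}
Indeed, let $y_1,y_2$ be the two local branches of the field $y$. The linear and quadratic loop equations \cite{BS} say that the correlators of $y_1+y_2$ and of $y_1y_2$ are holomorphic in $x$. By Hartogs' theorem the same holds for their normally ordered products with $y_1+y_2$, and hence for $y_1^2+y_2^2$ and $y_1^3+y_2^3$; compare \cite{DKPS}. Equations \eqref{eq:loop} persist when a constant is added to $y$.

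Put $r_+=c|\ep|^{1/2}$, $r_-=c\eta$ and $d_\pm(v)=|2\sinh\frac12(v-\mathsf a_\pm)|$. We call $\omega_{h,n}$ \emph{stable} if $2h-2+n>0$.

\begin{lemma}\label{lem:bound}
Let $\gamma\in\mathcal G$, and let $d_\pm(v_i)\gtrsim r_\pm$ for all $i$. The stable differentials defined by \eqref{eq:TR} satisfy
\[
|\omega_{h,n}|\lesssim|\ep|^{5-5h-2n}\prod_i\big(d_+(v_i)^{-2}+d_-(v_i)^{-2}\big)|dv_i| .
\]
For the polar part at $\mathsf a_\pm$ in the variable $v_i$, the term $d_\mp(v_i)^{-2}$ may be dropped. The polar part of $\omega_{g,1}$ at $\mathsf a_\pm$ is $O(|\ep|^{6-5g}r_\pm^{-6}d_\pm^{-2})\,dv$.
\end{lemma}

\begin{proof}
Let $w=\sqrt{1-\lambda^2}$, so that $|w|\asymp\eta$ and $|\arg w|<\pi/4$. Then
\begin{gather*}
x(\mathsf a_\pm+z)-x(\mathsf a_\pm)=z-\sinh z\mp w(\cosh z-1),\\
y(\mathsf a+z)-y(\mathsf a)=y_v(\mathsf a)\sinh z+y_{vv}(\mathsf a)(\cosh z-1).
\end{gather*}
We have $y_v(\mathsf a_\pm)=\frac{2s-1\pm w}{2s(1-s)}$, and the product of these two numbers is $\frac{\gamma^2-1}{s(1-s)}$. So $|y_v(\mathsf a_-)|\asymp\eta/s$ and $|y_v(\mathsf a_+)|\asymp|\ep|/\eta$. Also $y_{vv}(\mathsf a_-)=O(1/s)$ and $y_{vv}(\mathsf a_+)=O(1)$.

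For $|z|\leq c\eta$, the first formula gives $\sigma z=-z+O(z^2/\eta)$ and $\cosh z-\cosh\sigma z=O(z^3/\eta)$. Hence
\begin{equation}\label{eq:odd}
|y(z)-y(\sigma z)|\asymp|y_v(\mathsf a_\pm)\,z|,\qquad|dx|\asymp\eta|z\,dz|\qquad\text{for }|z|\leq r_\pm .
\end{equation}

Compute each residue in \eqref{eq:TR} on a circle whose radius is a small multiple of $r=r_\pm$. The denominator is $\gtrsim r^4|dz|$ and the numerator is $\lesssim r\,d_\pm(v_0')^{-2}$, where $v_0'=\log\zeta_0$. By induction, a term of the recursion for $\omega_{h,n}$ with $j$ factors $\omega_{0,2}$ contributes the constant $|\ep|^{8-5h-2n}r^{-6}(r^2/|\ep|)^j$. This suffices because $j\leq2$ and $r^2\gtrsim|\ep|$. For $\omega_{g,1}$ we have $j=0$, since $g\geq2$. The statement on the other variables follows from the symmetry of $\omega_{h,n}$.
\end{proof}

\begin{proposition}\label{prop:TR}
Under the substitution \eqref{eq:curve}, the correlators are the Taylor series in $\gamma$ of the differentials defined by topological recursion.
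\end{proposition}

The deformation $x\mapsto x+sy$ is an instance of the symplectic duality of \cite{BDKS}. We need modes of both signs, so we give a direct proof.

\begin{proof}
We first check that the differentials \eqref{eq:TR} satisfy \eqref{eq:cj}. At fixed $x$ we have $\partial_s\omega_{0,1}=-y\,dy=\frac12\Res_{0,\infty}y^2\omega_{0,2}$. The variational formula \cite[Section 5]{EO} then gives
\[
\partial_s\omega_{h,n}\big|_x=\tfrac12\Res_{0,\infty}y^2\,\omega_{h,n+1}.
\]
It applies because the vector field $y\,\partial_x$ is rational and regular at $0,\infty$: both sides have poles only at the critical points and satisfy the same linearized loop equations.

Now add up the residues of the rational form $G_{h,n}/dx^2$. Those at the critical points vanish by \eqref{eq:loop}. The one at $\zeta_i$ is $3d_i(E_{h,n-1}/dx_i^2)$. At $0$ and $\infty$ only $3y^2\omega_{h,n+1}$ is singular, since $dx$ has double poles there. This yields \eqref{eq:cj}.

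At $s=0$ the operators $a_k$ with $k>0$ act as the scalars $\tau\delta_{k,1}$. At $s=1$ the same is true of the $a_{-k}$. For $(h,n)=(0,1)$, these conditions and \eqref{eq:cj} determine the solution order by order in $\tau$, and \eqref{eq:curve} satisfies them.

For the other $(h,n)$, differentiating at fixed $\zeta$ instead of fixed $x$ removes the terms with $\omega_{0,1}$ from \eqref{eq:cj}. By induction on $2h-2+n$, the difference of the two versions of $\omega_{h,n}$ is therefore independent of $s$. Lemma~\ref{lem:bound}, together with the symmetry $(\gamma,\zeta)\mapsto(-\gamma,-\zeta)$, shows that \eqref{eq:TR} is holomorphic at $\gamma=0$. It also shows that the polar parts at $\mathsf a_-$ vanish as $s\to0$. So the difference involves only forms $\zeta_1^j\,dv_1$ with $j>0$. Letting $s\to1$ shows that it involves only $j<0$. Hence it is zero.
\end{proof}

\subsection{Contour integrals}
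By Wick's theorem, $\av{n_k}_g$, $\av{W_k}_g$ and $\av{L_k}_g$ are finite sums of double integrals of products of correlators. The variable $\zeta$ carries $X^k$ and the variable $\zeta'$ carries $X'^{-k}$. We integrate over circles $|\zeta|<|\zeta'|$ that lie between the two critical points. With this order, normal ordering does not change the integral of $\omega_{0,2}(\zeta,\zeta')$. The resulting formulas continue analytically to $\gamma\in\mathcal G$.

The operators $W_k$ and $L_k$ are unchanged when a constant is added to $\phi$, so we may choose the primitive of each correlator freely. For stable correlators we use the base point $\zeta=-1$. For $\omega_{0,2}$ we use $\frac12\coth\frac12(v_1-v_2)\,dv_1$, and subtract the same expression in $x$ on the diagonal.

\begin{lemma}\label{lem:away}
The series $[V]$ and $[L]$ are bounded on $|t|<1/e$ outside any neighbourhood of $1/e$.
\end{lemma}

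\begin{proof}
They converge for $|t|<1/e$, so we may assume that $\gamma$ stays away from $0$. By compactness and Lemma~\ref{lem:bound}, it suffices to find, for each $\gamma\in\mathcal G\setminus\{0\}$ and $s\in[0,1]$, circles on which $|X|<|X'|$. For $s=0$ take the radii $\frac1{10}$ and $\frac12$, and for $s=1$ their inverses.

For $0<s<1$ define $R$ by $\cosh R=1/|\gamma|$, so that $R\leq\re u_*$. The inequality $|t|\leq1/e$ says that $(\im\gamma)^2\leq\log\cosh R-\frac12\tanh^2R$. On the circles $\re u=\mp R$ we get
\[
\big(\re(\lambda\sinh u)\big)^2\leq|\gamma|^2\sinh^2R+(\im\gamma)^2\leq\tfrac12\tanh^2R+\log\cosh R<R^2 .
\]
These circles work after $R$ is decreased slightly.
\end{proof}

\section{Correlators near the critical point}\label{sec:crit}

In this section $\gamma\in\mathcal G$ is close to $1$. Then $|\mathsf a_+|\lesssim r_+$, and also $|\mathsf a_-|\lesssim r_-$ as long as $\mathsf a_-$ stays bounded.

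\subsection{The case $n=1$}
To the accuracy that we need, the dependence of $\omega_{g,1}$ on $\zeta$ is the same for all $g$ and $s$. Put $p=\zeta/(\zeta-1)^2$, $A_1=6\ep+\frac{36}5\ep^2$, $A_2=36\ep^2$, and
\[
\Phi=-\frac{\sinh v}\gamma\Big(\gamma p+2\ep p^2+\frac{36}5\ep^2p^3\Big),\qquad
\Omega=d\Phi=\frac{p+A_1p^2+A_2p^3}\gamma\,dv .
\]
Let $\hat x=v-\gamma\sinh v$ and $\hat y=y-y|_{v=0}=\gamma/p$. At $v=0$, the residues of $vp^jdv$ for $j=1,2,3$ are $1,-\frac16,\frac1{30}$, and those of $p^j\sinh v\,dv$ are $1,0,0$. Together with parity and the orders of vanishing, this gives
\begin{equation}\label{eq:mom}
\Res_{v=0}v\,\Omega=1,\qquad\Res_{v=0}\hat x^i\hat y^j\,\Omega=O(\ep^3)\quad\text{for all }i,j\geq0 .
\end{equation}

\begin{lemma}\label{lem:one}
Let $v$ lie in a fixed compact set with $|\im v|\leq\pi$, and put $\rho=\min(1,|v|)$. If $\rho\gtrsim\eta$ and $d_\pm(v)\gtrsim\rho$, then
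\[
\omega_{g,1}=DF\cdot\Omega+O(|\ep|^{6-5g}\rho^{-8})\,dv .
\]
\end{lemma}

\begin{proof}
We may assume that $|\ep|/\rho^2$ is small, since otherwise both $\omega_{g,1}$ and $DF\cdot\Omega$ are within the error term. Choose a circle about $v=0$ of radius $\asymp\rho$, at most $\rho/2$, and at distance $\gtrsim\rho$ from both critical points. It encloses $\mathsf a_+$. If it does not enclose $\mathsf a_-$, then $r_-\asymp\rho$, and the polar part at $\mathsf a_-$ is within the error term by Lemma~\ref{lem:bound}. It remains to treat the enclosed polar parts.

Let $E'$ and $G'$ be the parts of $E_{g,0}$ and $G_{g,0}$ that do not contain $\omega_{0,1}$. On the circle, in the coordinate $v$, we have
\[
|dx|\asymp\rho^2,\qquad E'=O(|\ep|^{6-5g}\rho^{-4}),\qquad G'=O(|\ep|^{6-5g}).
\]
Put $\check x=x-x|_{v=0}=\hat x+(s-\frac12)\hat y$. By \eqref{eq:loop},
\[
\oint\check x^i\omega_{g,1}=0,\qquad2\oint\check x^i\hat y\,\omega_{g,1}=-\oint\check x^i\frac{E'}{dx},\qquad
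3\oint\hat y^2\omega_{g,1}=-\oint\Big(3\hat y\frac{E'}{dx}+\frac{G'}{dx^2}\Big).
\]
Number the functions $1,v,\hat y,\hat x,\hat y^2,\hat x\hat y,\hat x^2$ as $\beta^{(0)},\dots,\beta^{(6)}$. Let $M=\sum_{\mathsf a}\Res_{\mathsf a}v\,\omega_{g,1}$, which is $O(|\ep|^{3-5g})$. Since $|s-\frac12|\lesssim\rho$, the three identities and \eqref{eq:mom} give
\[
\oint\beta^{(j)}(\omega_{g,1}-M\Omega)=O(|\ep|^{6-5g}\rho^{j-7}),\qquad0\leq j\leq6 .
\]
For $j=1$ this follows from the bound on the polar part at $\mathsf a_-$.

The enclosed polar parts are recovered by integrating against the kernel $\int_0^{v'}\omega_{0,2}(v,\cdot)$. After rescaling $v'$ by $\rho$, the $\beta^{(j)}$ are a small perturbation of a triangular basis modulo $v'^7$. So the kernel equals $\sum_jO(\rho^{-1-j})\beta^{(j)}(v')+O(\rho^{-8}v'^7)$. The last term has no residue against $\Omega$. Against the polar part at $\mathsf a_\pm$, on a circle of radius $\asymp r_\pm$, it gives $O(|\ep|^{6-5g}\rho^{-8})$. This proves the lemma with $M$ in place of $DF$.

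By \eqref{eq:sum}, $DF=\frac12\oint_{|\zeta|=1}E_{g,0}/dx$. By \eqref{eq:loop} this equals $\oint_{|\zeta|=10}y\,\omega_{g,1}$. Since $\oint_{|\zeta|=10}y\,\Omega=1$, we obtain $M=DF+O(|\ep|^{6-5g})$.
\end{proof}

\subsection{The choice of contours}

\begin{lemma}\label{lem:cont}
For each $k\geq1$ there are $R\asymp\eta+k^{-1/3}$ and circles $|\zeta|<1<|\zeta'|$, lying in a fixed compact subset of $\mathbb C^*$ at distance $\gtrsim R$ from $v=0$ and $v=\mathsf a_\pm$, such that
\begin{equation}\label{eq:gauss}
|X/X'|^k\lesssim\exp\big(-ckR(R^2+\theta^2+\theta'^2)\big),\qquad\theta=\arg\zeta,\quad\theta'=\arg\zeta'.
\end{equation}
Suppose that a contour crosses a critical point when it is moved to this position. Then \eqref{eq:gauss}, with the corresponding angle omitted, also holds when its variable is within $c\eta$ of that point. The point $\mathsf a_-$ is crossed only if $s\asymp1$.
\end{lemma}

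\begin{proof}
First let $\eta$ be below a small constant. Take $R=\frac32\eta+ck^{-1/3}$ and the circles $\re u=\mp R$. Write $1-\lambda=\eta^2e^{i\psi}$, so that $|\psi|\leq\pi/4+o(1)$. Both $|u_*|$ and $|v_0|$ are at most $(\sqrt2+o(1))\eta$, which gives the claim on distances. At $u=-R+i\theta$,
\begin{align*}
\re(u-\lambda\sinh u)&=-R+\re\lambda\,\sinh R\cos\theta+\im\lambda\,\cosh R\sin\theta\\
&\leq\frac{R^3}6-R\eta^2\cos\psi+\frac{\eta^4\sin^2\psi}R-\frac R3(1-\cos\theta)+O(R^5).
\end{align*}
For $R=\frac32\eta$ the first three terms add up to less than $-0.15\,\eta^3$. For our $R$ they are therefore at most $-cR^3+C/k$. The function is odd in $u$, so \eqref{eq:gauss} follows. At $u=-u_*$ its real part is asymptotic to $-\frac{2\sqrt2}3\eta^3\cos\frac{3\psi}2\leq-c\eta^3$, which gives the second claim.

Now let $\eta\asymp1$, and put $R=1$. At $\gamma=1$ we have $u_*=-v_0\geq c$. With this value of $u_*$, take the inner circle $\re u=u_1:=\max(0,u_*-3)$ and the outer circle $\re v=c'$ with $c'$ small. At $\gamma=1$,
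\[
\re(x'-x)\geq u_*-\tanh u_*-O(c')-u_1-\frac{\sinh u_1}{\cosh u_*}\geq c .
\]
Both circles lie in $-3\leq\re v\leq c'$, so this persists for $\gamma$ near $1$, uniformly in $s$. Only $\mathsf a_+$ is crossed.
\end{proof}

\subsection{The main estimate}
Near the cusp $y$ is close to $3$, and this constant produces a large telescoping term in $W_k$. We remove it by setting
\[
\widetilde W_k=W_k-\tfrac32\big((k+1)n_{k+1}-(k-1)n_{k-1}\big),\qquad n_0=0 .
\]
Let $\delta_\Omega\mathcal O$ be the part of $\av{\mathcal O}_g$ that contains $\omega_{g,1}$, with $\omega_{g,1}$ replaced by $\Omega$, integrated over $|\zeta|<1<|\zeta'|$. Integration by parts shows that it does not depend on the radii.

\begin{proposition}\label{prop:est}
Put $\mathcal E=|\ep|^{6-5g}e^{-ck\eta^3}$. Then
\[
\av{\widetilde W_k}_g=DF\cdot\delta_\Omega\widetilde W_k+O(\mathcal E),\qquad\av{L_k}_g=O(\mathcal E),\qquad
\av{n_k}_g=DF\cdot\delta_\Omega n_k+O(k^{2/3}\mathcal E),
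\]
and $\delta_\Omega n_k=O(e^{-ck\eta^3})$.
\end{proposition}

\begin{proof}
We move the contours to those of Lemma~\ref{lem:cont}, and estimate first the integrals and then the residues.

\emph{The integrals.} Polynomial factors in $kR^3$, $\theta/R$ and $\theta'/R$ are absorbed by \eqref{eq:gauss}. Up to such factors we may count $k$ as $R^{-3}$, $dv$ as $R$, $dx$ as $R^3$ and $\omega_{0,2}$ as $1$. A stable $\omega_{h,n}$ counts as $|\ep|^{5-5h-2n}R^{-n}$, and $\omega_{g,1}-DF\cdot\Omega$ counts as $|\ep|^{6-5g}R^{-7}$. The same counts hold for primitives. By Cauchy's inequality they are preserved by exterior differentiation.

Call a field \emph{classical} if it is replaced by its value on the curve \eqref{eq:curve}. A classical $dy$ counts as $R^2$, which amounts to counting a classical field $y\,dx$ as $R^5$.

Undifferentiated classical fields occur only in $W_k$. For $k\geq2$, these terms and the subtracted ones combine to $-k^{-2}\oint\!\oint(X/X')^k\mathcal K\av{dy\,dy'}_g$, where
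\begin{equation}\label{eq:K}
\mathcal K=k(\phi-\phi')-\frac{y+y'}2-\frac{3k^2(k\sinh\xi-\cosh\xi)}{k^2-1},\qquad\xi=x-x'.
\end{equation}
The functions $y-3$, $\xi$ and $\phi-\phi'-3\xi$ count as $R^2$, $R^3$ and $R^5$. So $\mathcal K$ counts as $R^2$, and the count $R^5$ is valid for these classical fields too. For $k=1$ we have $R\asymp1$ and no cancellation is needed.

Now $\widetilde W_k$ and $L_k$ count as $R^{-3}$ times a product of three fields. Apart from the main term, the possibilities are:
\[
\begin{array}{ll}
\text{two classical fields and }\omega_{g,1}-DF\cdot\Omega:&|\ep|^{6-5g},\\
\text{one classical field, two fields in stable correlators}:&|\ep|^{6-5g},\\
\omega_{0,2}\text{ and }\omega_{g-1,1}:&|\ep|^{8-5g}R^{-4},\\
\text{three fields in stable correlators}:&|\ep|^{9-5g}R^{-6}.
\end{array}
\]
All of them are $O(|\ep|^{6-5g})$, because $R^2\gtrsim|\ep|$. There is no main term in $L_k$, since at most one of its fields is classical. The operator $n_k$ counts as a product of two fields. This gives the error $|\ep|^{6-5g}R^{-2}$, and the count $R^4$ for $\delta_\Omega n_k$.

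\emph{The residues.} First move the contour that carries a single field. By \eqref{eq:loop} there is no residue, and this settles $n_k$. The other contour carries two fields; say it is the one with $X^k$. By \eqref{eq:loop}, $X^ky^2dx$ has no residue. Since $X^k\phi\,dy=d(X^k\phi y)-X^ky^2dx-kX^k\phi\,d\phi$, we are left with the following four cases. In the first three we integrate over a circle of radius $c\eta$, on which the counts hold with $\eta$ in place of $R$.

(i) $kX^k\phi^\circ d\phi^\circ$. The regularized diagonal term has the same count as before. In the other terms we integrate by parts to $\frac12k^2X^k(\phi^\circ)^2dx$, which gains at least a factor $\eta/R$.

(ii) $X^k\phi^\circ dy$ in $L_k$, with $dy$ classical. This also gains $\eta/R$.

(iii) $X^k\phi^\circ dy^\circ$ in $L_k$. Here no field is classical, and the term is $O(|\ep|^{8-5g}\eta^{-4}+|\ep|^{9-5g}\eta^{-6})$.

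(iv) $k^2X^k\phi\,\phi^\circ dx$ in $W_k$, with $\phi$ classical. By \eqref{eq:loop} we may replace $\phi$ by its $\sigma$-odd part. We integrate over a circle of radius $r\asymp r_\pm$. By \eqref{eq:odd} the odd part is $O(r^5)$ there, and $dx$ counts as $\eta r^2$. If $\phi^\circ$ does not come from $\omega_{g,1}$, this gains a factor $\eta r^6/R^7$. If it does, only the polar part contributes, and Lemma~\ref{lem:bound} gives
\[
R^5\cdot R^{-6}\cdot r^5\cdot|\ep|^{6-5g}r^{-7}\cdot\eta r^2\lesssim|\ep|^{6-5g}.
\]
In each case Lemma~\ref{lem:cont} supplies the factor $e^{-ck\eta^3}$.
\end{proof}

\section{The logarithmic term}\label{sec:means}

\begin{proposition}\label{prop:means}
There is a constant $\kappa_1$, independent of $g$, such that:
\begin{enumerate}
\item[(a)] $\E V(\Gamma)=\kappa_1d+\frac{18}5(g-1)\log d+O(1)$;
\item[(b)] $\E L(\Gamma)=O(\log d)$;
\item[(c)] $Nm=O(d^{-1/2})$;
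\item[(d)] with probability at least $1-d^{-10}$, for every $j$ all weights on level $j$ are at most
\[
C\log d\,\Big(\Big(\frac{\log d}d\Big)^{1/4}+\Big|\frac jN-\frac12\Big|\Big)^{-3}.
\]
\end{enumerate}
\end{proposition}

Write $\mathsf J_k=J_{2k}(2k)$ and $\mathsf J'_k=J'_{2k}(2k)$ for the values of the Bessel function and its derivative. Put
\[
\hat n_k=\int_0^1\delta_\Omega n_k\,ds,\qquad\hat w_k=\int_0^1\delta_\Omega\widetilde W_k\,ds .
\]
We use the following lemma, whose proof closes the section.

\begin{lemma}\label{lem:bessel}
Uniformly in $k$, we have $\hat n_k=O(k^{-5/3})$, $\hat w_k=O(k^{-7/3})$ and
\[
\hat n_k=\frac{2\mathsf J'_k}k+O(|\ep|^2k^{-1/3}),\qquad\hat w_k=\alpha_k+\beta_k\ep^2+O(|\ep|^3k^{-1/3}).
\]
Moreover $\hat n_1=2\mathsf J'_1-\frac45\mathsf J_1\ep^2+O(\ep^3)$, $\beta_k=O(k^{-4/3})$ and $\sum_k\beta_k=-\frac{36}{25}-\frac65\mathsf J_1$. Finally, $\sum_k\alpha_k=3+3\mathsf J'_1$.
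\end{lemma}

\subsection{Proof of Proposition~\ref{prop:means}}
We use the following consequence of Cauchy's formula on the circle $|et|=1-1/d$. If a series is $O(|1-et|^{-a})$ on $|t|<1/e$ with $a>1$, then its $d$-th coefficient is $O(e^dd^{a-1})$. An extra logarithm in the bound gives an extra $\log d$. By Lemma~\ref{lem:away}, only a neighbourhood of $\gamma=1$ needs attention.

Put $K=|\ep|^{-3/2}$. We write $\overline{\mathcal O}$ for $\int_0^1\av{\mathcal O}_g\,ds$. The error term of Proposition~\ref{prop:est} satisfies
\begin{equation}\label{eq:err}
\int_0^1\mathcal E\,ds\lesssim|\ep|^{6-5g}k^{-1/3}e^{-ck/K},\qquad
\sum_k\Big(1+\Big|\log\frac kK\Big|\Big)\int_0^1\mathcal E\,ds\lesssim|\ep|^{5-5g}.
\end{equation}

(a) Write $\log k=\log K+\log(k/K)$ in \eqref{eq:VL}. Summation by parts and \eqref{eq:sum} give
\[
[V]=3\log K\cdot(D+g-1)F+\sum_k\log\frac kK\cdot\overline{\widetilde W_k}+\frac32\log K\cdot\overline{n_1}-3DF+\sum_ke_k\overline{n_k},
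\]
with absolute constants $e_k=O(k^{-2})$. We insert Proposition~\ref{prop:est} and Lemma~\ref{lem:bessel}, using the expansion of $\hat w_k$ for $k\leq K$ and the bound $O(k^{-7/3})$ for $k>K$. Up to $O(|\ep|^{5-5g})$, and with a constant $\kappa_1$, we find
\begin{align*}
[V]&=\kappa_1DF+\log K\Big(3(g-1)F+\Big(3+3\mathsf J_1'-\sum\alpha_k\Big)DF-\Big(\tfrac65\mathsf J_1+\sum\beta_k\Big)\ep^2DF\Big)\\
&=\kappa_1DF+\log K\Big(3(g-1)F+\tfrac{36}{25}\ep^2DF\Big).
\end{align*}
Now $\ep^2DF=\frac54(g-1)F\,(1+O(\ep))$ and $\log K=-\frac34\log(1-et)+O(1)$. Since $\frac34(3+\frac95)=\frac{18}5$, we obtain
\[
[V]=\kappa_1DF+\tfrac{18}5(g-1)\,F\log\frac1{1-et}+O\big(|1-et|^{-\frac52(g-1)}\big).
\]
As $F=\mathrm{const}\cdot(1-et)^{-\frac52(g-1)}(1+O(\ep))$, part (a) follows by extracting coefficients.

(b) By \eqref{eq:VL} and \eqref{eq:err}, $[L]=O(|\ep|^{5-5g}\log K)$.

(c) Apply $Q$ once and twice to $e^{\tau a_{-1}/\hbar^2}|0\rangle$. With expectations taken at $s=0$, this gives
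\[
[N]=\tfrac12\tau^2\av{a_{-2}}_g,\qquad[N(N-1)P_3]=\tau^3\av{a_{-3}}_g,\qquad[N(N-1)P_0]=\tfrac12\tau^2\av{a_{-1}^2}_g .
\]
Hence $[Nm]=\av{\frac1{18}\tau^3a_{-3}+\frac14\tau^2a_{-1}^2-\frac14\tau^2a_{-2}}_g$. We evaluate this on the circle $|\zeta|=\frac12$, where Lemmas~\ref{lem:bound} and~\ref{lem:one} hold in the limit $s\to0$. In particular $[Nm]$ is bounded away from $t=1/e$.

Near $t=1/e$, the terms without $\omega_{g,1}$ are $O(|\ep|^{6-5g})$. We have $\tau/X=\gamma e^{\gamma\zeta}/\zeta$ and $\tau\av{a_{-1}}_0=\gamma^2-\frac12\gamma^4$. So, up to the same error, $[Nm]$ equals $DF$ times
\[
\Res_{\zeta=0}\Big(\frac{\gamma^3}{18\zeta^3}+\Big(\frac{\gamma^4}6-\frac{\gamma^2}4\Big)\frac1{\zeta^2}\Big)\Omega
=\gamma\Big(\frac\gamma{18}(3+4A_1+A_2)+\Big(\frac{\gamma^2}6-\frac14\Big)(2+A_1)\Big).
\]
The two summands in the last bracket are $\pm(\frac16+\frac76\ep+\frac{34}{15}\ep^2)+O(\ep^3)$. Therefore $[Nm]=O(|\ep|^{6-5g})$, which proves (c).

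(d) The series $\av{n_k}_g$ has non-negative coefficients. Its $d$-th coefficient is
\[
\frac{H_{g,d}}{N!}\sum_j\binom Njs^j(1-s)^{N-j}\,k\;\E\,\#\{\text{weights equal to $k$ on level $j$}\}.
\]
Take $s=j/N$, so that the $j$-th binomial probability is at least $1/(N+1)$. Take $\ep=(\log d/d)^{1/2}$, so that $(et)^{-d}\leq d^3$. By \eqref{eq:H} and Proposition~\ref{prop:est}, level $j$ contains the weight $k$ with probability at most $d^Ce^{-ck\eta^3}$. A union bound over $j$ and $k\leq d$ finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:bessel}}
\emph{Integration in $s$.} The quantity $\delta_\Omega\mathcal O$ is the first variation of the classical value of $\mathcal O$ when $y\,dx$ changes by $\Omega$ at fixed $x$. We may equally vary at fixed $y$, with $\delta x=-\Omega/dy$ and $\delta\phi=\Phi+y\,\delta x$. These variations do not depend on $s$. So the varied curve still satisfies $\partial_sx=y$ and, up to a constant, $\partial_s\phi=\frac12y^2$. On this curve $n_k$ and $W_k$ are the $s$-derivatives of
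\[
-\frac1{k^3}\oint\!\!\oint(X/X')^k\frac{dy\,dy'}{y-y'}\qquad\text{and}\qquad
-\frac1{k^2}\oint\!\!\oint(X/X')^k\Big(\phi-\phi'-\frac{y+y'}k\Big)\frac{dy\,dy'}{y-y'},
\]
where we choose the circles with $|\zeta\zeta'|<1$.

At $s=0$ we shrink the $\zeta$-contour to $0$. The integrands are regular there, except for $W_1$, whose primitive equals $-2\tau a_{-1}$. Its variation is $-2\tau\oint_{|\zeta|>1}X^{-1}\Omega$, which is $-2+O(\ep^3)$ by \eqref{eq:mom}. At $s=1$ we expand the $\zeta'$-contour to $\infty$. This gives the opposite term for $W_1$, together with a residue at $\zeta'=1/\zeta$. At that pole
\[
x-x'=\xi=2\hat x,\qquad\phi-\phi'=\psi:=2\gamma\sinh v\,(2-\gamma^2-\gamma\cosh v),
\]
with variations $\delta\xi=-2\Omega/dy$ and $\delta\psi=2\Phi+y\,\delta\xi$. Hence, integrating over a circle $|\zeta|<1$,
\begin{equation}\label{eq:single}
\hat n_k=\frac2{k^2}\oint e^{k\xi}\Omega,\qquad
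\int_0^1\delta_\Omega W_k\,ds=\frac2{k^2}\oint e^{k\xi}\big((k\psi-y)\Omega-\Phi\,dy\big)+\delta_{k,1}\big(4+O(\ep^3)\big).
\end{equation}

\emph{Uniform bounds.} For $k\geq2$, the formula for $\hat w_k$ is obtained by replacing $k\psi-y$ with the kernel \eqref{eq:K}. Use the inner contour of Lemma~\ref{lem:cont} for $s=\frac12$. The counts of Proposition~\ref{prop:est} give $\hat n_k=O(k^{-5/3})$ and $\hat w_k=O(k^{-7/3})$. The same bounds hold for all complex $\ep$ with $|\ep|\leq ck^{-2/3}$, because then $kR^3=O(1)$ and \eqref{eq:gauss} needs no condition on $\arg\ep$. Cauchy's inequality gives the stated remainders once the Taylor coefficients are known.

\emph{Taylor coefficients.} Put $\mathsf P_j=\oint e^{k\xi}p^jdv$ and $\mathsf Q_j=\oint e^{k\xi}p^j\sinh v\,dv$. Then $\mathsf P_0=J:=J_{2k}(2k\gamma)$ and $\mathsf Q_0=-J'$, where $J'=J'_{2k}(2k\gamma)$. Integration by parts gives
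\[
2j\,\mathsf Q_{j+1}=k(2\ep\mathsf P_j-\gamma\mathsf P_{j-1}),\qquad
(2j-1)\mathsf P_j+\tfrac{j-1}2\mathsf P_{j-1}=k(2\ep\mathsf Q_j-\gamma\mathsf Q_{j-1}).
\]
Modulo $\ep^3$ we obtain $I:=\oint e^{k\xi}\Omega=k\gamma J'+\frac85k^2\ep^2J$ and
\begin{align*}
\oint e^{k\xi}\psi\,\Omega&=\gamma J'-\tfrac{16}5\ep^2\mathsf Q_1,\\
\oint e^{k\xi}y\,\Omega&=(\gamma^2+2\gamma)I+J+A_1\mathsf P_1+A_2\mathsf P_2,\\
-\oint e^{k\xi}\Phi\,dy&=2J+\big(4\ep+\tfrac{18}5\ep^2\big)\mathsf P_1+\tfrac{72}5\ep^2\mathsf P_2 .
\end{align*}
When $\mathsf P_1$ and $\mathsf P_2$ are eliminated, $\mathsf Q_1$ cancels. The second integral in \eqref{eq:single} becomes $(1-2\ep)k\gamma J'+J-(\gamma^2+2\gamma)I$. Bessel's equation gives $\gamma J'=\mathsf J'_k-2k\ep^2\mathsf J_k$ and $J=\mathsf J_k-(2\ep+\ep^2)k\mathsf J'_k$ modulo $\ep^3$. Therefore, modulo $\ep^3$,
\[
\hat n_k=\frac{2\mathsf J'_k}k-\frac45\mathsf J_k\ep^2,\qquad
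\int_0^1\delta_\Omega W_k\,ds=\frac{2\mathsf J_k}{k^2}-\frac{4\mathsf J'_k}k+4\delta_{k,1}-\Big(\frac{4\mathsf J'_k}k+\frac85\mathsf J_k\Big)\ep^2 .
\]
There are no linear terms, and
\[
\beta_k=-\frac{4\mathsf J'_k}k-\frac85\mathsf J_k+\frac65\big((k+1)\mathsf J_{k+1}-(k-1)\mathsf J_{k-1}\big).
\]
By \cite[\S8.42]{Wa}, $\mathsf J_k=c'k^{-1/3}+c''k^{-5/3}+O(k^{-7/3})$ and $\mathsf J'_k=O(k^{-2/3})$. The terms of order $k^{-1/3}$ in $\beta_k$ cancel, so $\beta_k=O(k^{-4/3})$.

\emph{The sums.} By \eqref{eq:sum} we have $\sum\overline{n_k}=DF$ and $\sum\overline{\widetilde W_k}=3(D+g-1)F+\frac32\overline{n_1}$. Divide by $DF$ and let $\ep\to0$, using Proposition~\ref{prop:est}, \eqref{eq:err} and dominated convergence. This gives $\sum\mathsf J'_k/k=\frac12$ and $\sum\alpha_k=3+3\mathsf J'_1$.

Finally, let $\theta(M)$ be the inverse function of $M=\theta-\sin\theta$. Bessel's integral gives $\mathsf J_k=\frac1\pi\int_0^\pi\cos(2kM)\,\theta'(M)\,dM$, and so
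\[
\sum_{k\leq n}\mathsf J_k=-\frac12+\frac1\pi\int_0^\pi\frac{\sin(2n+1)M}{2\sin M}\,\theta'(M)\,dM .
\]
We have $\theta'(\pi)=\frac12$, and near $0$ there is a convergent expansion $\theta'(M)=\mathrm{const}\cdot M^{-2/3}+\frac1{10}+O(M^{2/3})$. The singular term contributes a multiple of $n^{2/3}$, plus $o(1)$. By Dirichlet's theorem the rest of the integral tends to $\frac14(\frac1{10}+\frac12)$. Comparing with the asymptotics of $\mathsf J_k$, we get $\sum_{k\leq n}\mathsf J_k=\frac32n\mathsf J_n-\frac7{20}+o(1)$. Hence
\[
\sum_k\beta_k=-2+\frac85\cdot\frac7{20}-\frac65\mathsf J_1=-\frac{36}{25}-\frac65\mathsf J_1 .\eqno\qed
\]

\section{The period matrix}\label{sec:period}

\begin{proposition}\label{prop:period}
We have $-C\sqrt{\log d}\leq\E_0\log\det Y\leq C\log\log d$.
\end{proposition}

\begin{proof}
\emph{The upper bound.} Choose an integral basis of simple cycles $\chi_i$. Then $\det Y\leq\prod_iY(\chi_i,\chi_i)$. We have $\sum_e|\log|q_e||\leq1$, so \eqref{eq:mean} and \eqref{eq:Y} give $\E_0[Y(\chi_i,\chi_i)\mid\Gamma]\leq1+L(\Gamma)$. Now apply Jensen's inequality and Proposition~\ref{prop:means}(b).

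\emph{Removing one vertex.} Let $\Gamma_j$ be the subgraph spanned by the vertices $1,\dots,j$. Plumbing only its edges gives a possibly disconnected surface, and a form $Y_j$ on $H_1(\Gamma_j,\mathbb R)$. This is the restriction of $Y$ when $q_e=0$ for all edges outside $\Gamma_j$. We have $Y_N=Y$ and $\det Y_0=1$.

For $\re w>-\delta$, let $Y_j(w)$ be obtained by replacing $b_j$ with $e^wb_j$. This multiplies $q_e$ by $e^{-w/k_e}$ for the edges descending from $j$, of which there are at most two. For $l\geq0$ put
\[
h_j(l)=\E_0[\log\det Y_j(l)\mid\Gamma],\qquad M_j=-\int_0^\infty h_j''(l)\,dl .
\]
Translation of $\im w$ preserves the Haar measure, so $-h_j''=4\,\E_0\big[\|\partial_wY_j\|^2_{Y_j}\mid\Gamma\big]$. Harnack's inequality gives $\|\partial_wY_j\|_{Y_j}\lesssim1/(\delta+\re w)$. Therefore
\begin{equation}\label{eq:M}
0\leq h_j'\leq M_j\lesssim1/\delta .
\end{equation}

We claim that $\E M_j\leq m$. Multiply $b_{j+1},\dots,b_N$ by a large number, and let $b_j$ move in the annulus $0<\re w<l$. By Lemma~\ref{lem:mass}, the mean of $4\int_0^l\|\partial_wY\|_Y^2\,d\re w$ is at most $m$. The norm of a bilinear form can only decrease under restriction to the subspace $H_1(\Gamma_j,\mathbb R)$. As the large number tends to infinity, the restricted form tends to $Y_j$ together with its derivative, by \eqref{eq:Y}. Letting $l\to\infty$ proves the claim.

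Let $k=k^{(j)}$ be the largest weight descending from $j$. We show that
\begin{equation}\label{eq:step}
h_j(0)\geq h_{j-1}(0)-CkM_j-C\big(b_1(\Gamma_j)-b_1(\Gamma_{j-1})\big),
\end{equation}
where $b_1$ is the first Betti number. Let $Y'$ be the restriction of $Y_j$ to $H_1(\Gamma_{j-1},\mathbb R)$. It is positive and pluriharmonic in the descending $q_e$ on the whole unit polydisc, and it equals $Y_{j-1}$ at the centre. For $\re w\geq k$ these $q_e$ have modulus at most $1/e$. Harnack's inequality then gives
\begin{equation}\label{eq:har}
\tfrac13Y_{j-1}\leq Y'\leq3Y_{j-1}.
\end{equation}
By \eqref{eq:M} we have $h_j(0)\geq h_j(k)-kM_j$, so it remains to bound $h_j(k)$.

Suppose that the Betti number increases. Then $\det Y_j/\det Y'$ is the minimum of $Y_j(\chi,\chi)$ over the real cycles with $\chi_e=1$ on a given descending edge $e$. By \eqref{eq:neck} it is at least $1/2\pi$ when $\re w=k$. With \eqref{eq:har} this gives $h_j(k)\geq h_{j-1}(0)-C$.

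Suppose that the Betti number stays the same. Then $Y'=Y_j$ and $h_j(\infty)=h_{j-1}(0)$. By \eqref{eq:har}, for $l\geq k$ the quantity $-h_j''(l)$ is comparable to $\mathsf n(l)=\E_0\big[\|\partial_wY_j(l)\|^2_{Y_{j-1}}\mid\Gamma\big]$. The form $\partial_wY_j$ is a series in exponentials $e^{-aw}$ with $a\geq1/k$. By Parseval's identity in $\im w$, $\mathsf n(l)$ is a positive combination of the functions $e^{-2al}$. Hence
\[
h_j(\infty)-h_j(k)=-\int_k^\infty(l-k)\,h_j''\,dl\lesssim\int_k^\infty(l-k)\,\mathsf n\,dl\leq\frac k2\int_k^\infty\mathsf n\,dl\lesssim kM_j .
\]
This proves \eqref{eq:step}.

\emph{The lower bound.} Summing \eqref{eq:step} over $j$ gives
\[
\E_0\log\det Y\geq-C-C\sum_j\E\big[k^{(j)}M_j\big].
\]
The weight $k^{(j)}$ lies on level $j-1$. By \eqref{eq:M}, the exceptional event in Proposition~\ref{prop:means}(d) contributes $O(d^{-10}\cdot Nd/\delta)=o(1)$ to the sum. On the complementary event we use $\E M_j\leq m$ and Proposition~\ref{prop:means}(c). The contribution is at most
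\[
Cm\log d\sum_j\Big(\Big(\frac{\log d}d\Big)^{1/4}+\Big|\frac jN-\frac12\Big|\Big)^{-3}
\lesssim Nm\log d\,\Big(\frac d{\log d}\Big)^{1/2}\lesssim\sqrt{\log d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Insert parts (a) and (c) of Proposition~\ref{prop:means}, and Proposition~\ref{prop:period}, into Proposition~\ref{prop:red}. We obtain
\[
\E\,\cD=\big(\kappa'_\nu+\tfrac16\kappa_1\big)d+\tfrac16\cdot\tfrac{18}5(g-1)\log d+O\big(\sqrt{\log d}\,\big).\qedhere
\]
\end{proof}

\begin{thebibliography}{BKLPS}

\bibitem[APPS]{APPS} M.~Ang, M.~Park, J.~Pfeffer, S.~Sheffield, \emph{Brownian loops and the central charge of a Liouville random surface}, Ann. Probab. 50 (2022).

\bibitem[BKLPS]{BKLPS} G.~Borot, R.~Kramer, D.~Lewanski, A.~Popolitov, S.~Shadrin, \emph{Special cases of the orbifold version of Zvonkine's $r$-ELSV formula}, Michigan Math. J. 70 (2021).

\bibitem[BS]{BS} G.~Borot, S.~Shadrin, \emph{Blobbed topological recursion: properties and applications}, Math. Proc. Cambridge Philos. Soc. 162 (2017).

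\bibitem[BM]{BM} V.~Bouchard, M.~Mari\~no, \emph{Hurwitz numbers, matrix models and enumerative geometry}, Proc. Sympos. Pure Math. 78 (2008).

\bibitem[BK]{BK} D.~Boulatov, V.~Kazakov, \emph{The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents}, Phys. Lett. B 186 (1987).

\bibitem[BDKS]{BDKS} B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{Symplectic duality for topological recursion}, Trans. Amer. Math. Soc. 378 (2025).

\bibitem[CJM]{CJM} R.~Cavalieri, P.~Johnson, H.~Markwig, \emph{Tropical Hurwitz numbers}, J. Algebraic Combin. 32 (2010).

\bibitem[Da]{Da} F.~David, \emph{Conformal field theories coupled to 2-D gravity in the conformal gauge}, Modern Phys. Lett. A 3 (1988).

\bibitem[De]{De} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).

\bibitem[DK]{DK} J.~Distler, H.~Kawai, \emph{Conformal field theory and 2D quantum gravity}, Nuclear Phys. B 321 (1989).

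\bibitem[DKPS]{DKPS} P.~Dunin-Barkowski, R.~Kramer, A.~Popolitov, S.~Shadrin, \emph{Loop equations and a proof of Zvonkine's $qr$-ELSV formula}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[ELSV]{ELSV} T.~Ekedahl, S.~Lando, M.~Shapiro, A.~Vainshtein, \emph{Hurwitz numbers and intersections on moduli spaces of curves}, Invent. Math. 146 (2001).

\bibitem[EMS]{EMS} B.~Eynard, M.~Mulase, B.~Safnuk, \emph{The Laplace transform of the cut-and-join equation and the Bouchard--Mari\~no conjecture on Hurwitz numbers}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[EO]{EO} B.~Eynard, N.~Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. 1 (2007).

\bibitem[Fay]{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[Fr]{Fr} G.~Freixas i Montplet, \emph{An arithmetic Riemann--Roch theorem for pointed stable curves}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009); arXiv:0710.3374.

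\bibitem[GJV]{GJV} I.~Goulden, D.~Jackson, R.~Vakil, \emph{The Gromov--Witten potential of a point, Hurwitz numbers, and Hodge integrals}, Proc. London Math. Soc. 83 (2001).

\bibitem[GRV]{GRV} C.~Guillarmou, R.~Rhodes, V.~Vargas, \emph{Polyakov's formulation of 2d bosonic string theory}, Publ. Math. IH\'ES 130 (2019).

\bibitem[IM]{IM} N.~Ishibashi, K.~Murakami, \emph{Multiloop amplitudes of light-cone gauge bosonic string field theory in noncritical dimensions}, arXiv:1307.6001.

\bibitem[Ka]{Ka} V.~Kalvin, \emph{Polyakov--Alvarez type comparison formulas for determinants of Laplacians on Riemann surfaces with conical singularities}, J. Funct. Anal. 280 (2021); arXiv:1910.00104.

\bibitem[KK]{KK} V.~Kalvin, A.~Kokotov, \emph{Metrics of constant positive curvature with conical singularities, Hurwitz spaces, and $\det\Delta$}, Int. Math. Res. Not. (2019); arXiv:1612.08660.

\bibitem[KPZ]{KPZ} V.~Knizhnik, A.~Polyakov, A.~Zamolodchikov, \emph{Fractal structure of 2d quantum gravity}, Modern Phys. Lett. A 3 (1988).

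\bibitem[KKZ]{KKZ} A.~Kokotov, D.~Korotkin, P.~Zograf, \emph{Isomonodromic tau function on the space of admissible covers}, Adv. Math. 227 (2011).

\bibitem[Ma]{Ma} S.~Mandelstam, \emph{Interacting-string picture of dual-resonance models}, Nuclear Phys. B 64 (1973).

\bibitem[Na]{Na} F.~Naud, \emph{Determinants of Laplacians on random hyperbolic surfaces}, arXiv:2301.09965.

\bibitem[Wa]{Wa} G.~N.~Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem[Zv]{Zv} D.~Zvonkine, \emph{Enumeration of ramified coverings of the sphere and 2-dimensional gravity}, arXiv:math/0506248.

\end{thebibliography}

\end{document}
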